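# Connected components of surface group character varieties and the classification of higher Teichmüller spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a noncompact real form of a complex simple Lie group, and consider representations into $G$ of the fundamental group of a closed surface of genus $g\ge2$. We prove that, outside the Cayley ($\Theta$-positive) components, a connected component of the character variety is determined by the topological type of the flat bundle. We deduce that a component consists entirely of discrete and faithful representations if and only if it is $\Theta$-positive or maximal. This settles the four conjectures of Bradlow, Collier, García-Prada, Gothen and Oliveira.

## 1. Introduction

Let $X$ be a closed Riemann surface of genus $g\ge2$, with canonical bundle $\omega$. Let $G$ be a noncompact Lie group whose complexified Lie algebra $\mathfrak g$ is simple, and assume that $\mathrm{Ad}$ has finite kernel and takes values in $\mathrm{Int}(\mathfrak g)$. This includes the real forms of complex simple groups, connected or not, and the finite covers of their identity components.

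Let $\mathcal X(G)$ be the space of conjugacy classes of reductive representations $\pi_1X\to G$. The *topological type* of a representation is the isomorphism class of its principal $G$-bundle. For connected $G$, this is the obstruction class in $\pi_1G$.

### Previous results

The topological type determines the component for compact groups (Ramanathan [Ra]) and for complex groups (Li [Li]). For real groups there are further components. The first examples were Hitchin components [Hi2] and components of maximal representations [BGG2, BIW]. Kydonakis, Sun and Zhao [KSZ] extended the invariants of maximal components to parabolic Higgs bundles and obtained lower bounds for the number of components. The underlying question, whether the known invariants account for all components, has been open even for closed surfaces. We answer it for closed surfaces.

Bradlow, Collier, García-Prada, Gothen and Oliveira [BCGGO] unified the known extra components as *Cayley components*, attached to *magical* $\mathfrak{sl}_2$-triples. Cayley components consist of $\Theta$-positive representations in the sense of Guichard–Wienhard. Positive representations are discrete and faithful [GLW] and fill out connected components [BGLPW]. The introduction of [BCGGO] conjectures the following.

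1. A representation is $\Theta$-positive if and only if it lies in a Cayley component.
2. The only *higher Teichmüller spaces* (components consisting of discrete and faithful representations) are the Cayley components and the maximal components of non-tube Hermitian groups.
3. Components that are not higher Teichmüller spaces are determined by topological type.
4. Components that are neither Cayley nor maximal are determined by topological type.

The cases recorded there as known are:

- $\mathrm{PSL}_n\mathbb R$ (Goldman [Go2], Hitchin [Hi1, Hi2]);
- $\mathrm{SU}(p,q)$ [BGG1, BGGH];
- $\mathrm{SO}(2,3)$ (García-Prada–Mundet i Riera, Gothen–Oliveira);
- $\mathrm{SO}(p,q)$ with $2<p<q$ [ABCGGO];
- $\mathrm{SU}^*(2n)$ and $\mathrm{Sp}(2p,2q)$ (García-Prada–Oliveira).

The cases listed as open are $\mathrm{Sp}(2n,\mathbb R)$ for $n>2$, $\mathrm{SO}^*(2n)$, $\mathrm{SO}(2,n)$ for $n>3$, and all exceptional groups. See also the survey [Br].

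### New results

**Theorem A.** *Two points of $\mathcal X(G)$ outside the Cayley components lie in the same connected component if and only if they have the same topological type.*

**Theorem B.** *A component of $\mathcal X(G)$ consists entirely of discrete and faithful representations if and only if it is a Cayley component, or $G$ is Hermitian of non-tube type and the component is maximal. A representation is $\Theta$-positive for some $\Theta$ if and only if it lies in a Cayley component.*

These theorems prove all four conjectures. They rest on a classification of the local minima of the energy (Hitchin's function), including the singular ones.

**Theorem C.** *At a local minimum of the energy on $\mathcal X(G)$ outside the Cayley components, the equivariant harmonic map is constant, or $G$ is Hermitian and the map is holomorphic or antiholomorphic.*

**Corollary D.** *Let $G$ be connected, and let $N$ be the number of Cayley components. The number of components of $\mathcal X(G)$ is*

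- *$|\pi_1G|+N$, if $G$ is not Hermitian;*
- *$N$ plus the number of $c\in\pi_1G$ satisfying the Milnor–Wood inequality strictly, if $G$ is of tube type;*
- *the number of $c\in\pi_1G$ satisfying the Milnor–Wood inequality, if $G$ is Hermitian of non-tube type.*

With the known values of $N$ [Hi2, BGG2, GGM2], this gives for example:

| $G$ | number of components |
|---|---|
| $\mathrm{Sp}(2n,\mathbb R)$, $n\ge3$ | $6\cdot2^{2g}+2n(g-1)-1$ |
| $\mathrm{SO}_0(2,n)$, $n\ge4$ | $2^{2g+2}+8g-10$ |
| $\mathrm{SO}^*(2n)$, $n\ge3$ | $4\lfloor n/2\rfloor(g-1)+1$ |
| adjoint split $G_2$ and $E_8$ | $3$ |
| $F_{4(-20)}$ and $E_{6(-26)}$ | $1$ |

### Method

We follow Hitchin's strategy of studying minima of the energy. Section 3 extends the criterion of [Hi2, BGG1] for smooth local minima to singular ones. It uses Goldman's quadratic model [Go1], an exact energy identity related to Spinaci's variation formulas [Sp], and a convexity argument in the spirit of Kim–Pansu [KP]. Section 4 solves the resulting Lie-theoretic problem without case analysis. Section 5 proves connectedness of the holomorphic minima by obstruction theory. Section 6 constructs a representation with an elliptic element in every non-maximal topological type.

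## 2. Notation and quoted results

Let $K\subset G$ be maximal compact, with Lie algebra $\mathfrak k$ and complexification $H$. Write $\mathfrak g=\mathfrak h\oplus\mathfrak m$ for the complexified Cartan decomposition, $\theta$ for its involution, and $B$ for the Killing form. Let $x\mapsto x^*$ be the conjugate-linear map equal to $-\theta$ on $\mathrm{Lie}\,G$. Then $B(x,y^*)$ is a Hermitian inner product.

### Higgs bundles

Let $E$ be a smooth principal $K$-bundle on $X$. A Higgs bundle is a pair $(A,\varphi)$, where $A$ is a connection on $E$ and $\varphi\in\Omega^{1,0}(E(\mathfrak m))$ satisfies $\bar\partial_A\varphi=0$. It is *semistable* if every $\mathrm{ad}\,\varphi$-invariant holomorphic subbundle of $E(\mathfrak g)$ has degree $\le0$. We use the norms
$$\|\eta\|^2=i\int B(\eta\wedge\eta^*),\qquad \|\beta\|^2=-i\int B(\beta\wedge\beta^*)$$
on $(1,0)$-forms and $(0,1)$-forms respectively. The following facts are standard [Hi1, Co, Si1, Si2, GGM1, Sc].

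**(F1)** The space $\mathcal X(G)$ is homeomorphic to the moduli space of semistable Higgs bundles. In a holomorphic family of Higgs bundles, the non-semistable locus is a closed analytic subset, and its complement maps continuously to $\mathcal X(G)$.

Every point of $\mathcal X(G)$ is represented by a flat connection $D=d_A+\psi$, where $\psi=\varphi+\varphi^*$ and $(A,\varphi)$ is a polystable Higgs bundle. The energy $\mathcal E=\|\varphi\|^2$ is continuous and proper. For *any* flat connection $d_{A'}+\varphi'+\varphi'^*$, the energy of its semisimplification is at most $\|\varphi'\|^2$ (see also [Sp]).

**(F2)** For $D$ as in (F1), the Laplacians of $D$, of $D''=\bar\partial_A+\mathrm{ad}\,\varphi$ and of $D-D''$ on $E(\mathfrak g)$-valued forms are proportional. Hence the centralizer $\mathfrak z=\ker D\subset\Omega^0(E(\mathfrak g))$ is the space of holomorphic sections commuting with $\varphi$. Its elements are $A$-parallel and commute with $\varphi^*$, and it is stable under $\theta$ and $x\mapsto x^*$.

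### Cayley components

An $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\mathfrak h$ and $e,f\in\mathfrak m$ is *magical* if its centralizer lies in $\mathfrak h$ and all highest weight vectors of positive weight in $\mathfrak g$ lie in $\mathfrak m$. The weights of $h$ are then even [BCGGO].

Let $C$ be the centralizer of such a triple in $\mathrm{Int}(\mathfrak g)^\theta$. Take a holomorphic $C$-bundle $E_C$ and the frame bundle of $\omega^{-1}$, and extend the structure group by $(c,t)\mapsto c\,t^{h/2}$. On the resulting bundle, $e$ is a global section of $E(\mathfrak m)\otimes\omega$. A Higgs bundle has *Slodowy form* if, after applying $\mathrm{Ad}$, its bundle is of this kind and $\varphi=e+\nu$, with $\nu$ valued in $\mathfrak m\cap\ker\mathrm{ad}f$.

**(F3)** The points of $\mathcal X(G)$ defined by semistable Higgs bundles of Slodowy form make up a union of components, the *Cayley components* ([BCGGO, Theorem B]; compare [CTW, Definition 6.15]). They consist of $\Theta$-positive representations ([BCGGO, Introduction], using [GLW]).

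In [BCGGO] this locus is defined as the image of the polystable data $(E_C,\nu)$. The two descriptions agree. Since $B(h,\mathrm{Lie}\,C)=0$, a destabilizing reduction of the data also destabilizes the Higgs bundle. Replacing semistable data by their polystable degeneration does not change the point of the moduli space.

### Hermitian groups

**(F4)** (See [BGR, BIW, BCGGO].) The group $G$ is Hermitian when $\mathfrak h$ has nonzero centre. The centre is then spanned by an element $z$ whose $\pm1$-eigenspaces give $\mathfrak m=\mathfrak m^+\oplus\mathfrak m^-$. The orbits of $H^0$ on $\mathfrak m^+$ are indexed by a rank $0,\dots,r$. If $e_1,\dots,e_r$ are normalized root vectors for Harish-Chandra's strongly orthogonal roots, then $e_1+\dots+e_j$ has rank $j$. Let $O$ be the open orbit.

- In *non-tube type*, $\mathfrak m^+\setminus O$ has complex codimension at least $2$. There are no magical triples and no positive structures.
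- In *tube type*, there is a homogeneous polynomial $P$ on $\mathfrak m^+$, transforming by a character $\chi$, with $P(\sum x_je_j)=\prod x_j$. We have $O=\{P\ne0\}$, and the rank $r-1$ orbit is $O'=\{P=0,\ dP\ne0\}$. The other orbits have complex codimension at least $3$. Each $e\in O$ lies in a magical triple with $h=2z$. The Cayley components are exactly the maximal components.

In both cases, maximal representations are discrete and faithful.

## 3. Local minima of the energy

A parallel section $\zeta$ of $E(i\mathfrak k)$ reduces the structure group to the centralizer of an element of $i\mathfrak k$, which we also call $\zeta$. Let $\mathfrak h_k$ and $\mathfrak m_k$, for $k\in\mathbb R$, be the eigenspaces of $\mathrm{ad}\,\zeta$. We call $\zeta$ a *grading* of $(A,\varphi)$ if $[\zeta,\varphi]=\varphi$. A grading gives two-term complexes
$$C_k:\quad E(\mathfrak h_k)\xrightarrow{\ \mathrm{ad}\,\varphi\ }E(\mathfrak m_{k+1})\otimes\omega .$$

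**Proposition 3.1.** *Suppose that $\mathcal E$ attains its minimum on an open set $\mathcal U\subset\mathcal X(G)$. Then some minimizer in $\mathcal U$ has abelian centralizer $\mathfrak z$ and admits a grading such that the map in $C_k$ is an isomorphism for every $k>0$.*

We need three lemmas. The first is the Riemann–Roch argument of [BGG1].

**Lemma 3.2.** *Let $(A,\varphi)$ be semistable and graded. If the cokernel $\mathcal Q$ of the map in $C_k$ has positive rank, then it has a non-torsion global section. If $\mathbb H^1(C_k)=0$, then the map is an isomorphism.*

*Proof.* Let $Q=\mathcal Q/\text{torsion}$. The Killing form identifies $Q^*\otimes\omega$ with a subbundle of $E(\mathfrak m_{-k-1})$ killed by $\mathrm{ad}\,\varphi$. That subbundle has degree $\le0$, so $h^0(Q)\ge(g-1)\operatorname{rk}Q$. Sections of $Q$ lift to $\mathcal Q$, which proves the first claim.

The kernel $\mathcal K$ also has degree $\le0$, so $h^1(\mathcal K)\ge(g-1)\operatorname{rk}\mathcal K$. The second claim now follows from the exact sequence
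$$0\to H^1(\mathcal K)\to\mathbb H^1(C_k)\to H^0(\mathcal Q)\to0.\qquad\square$$

Let $D=d_A+\psi$ be as in (F1). Every real $1$-form $a$ with values in $E(\mathfrak g)$ is uniquely $v+\bar v$, where
$$v=\beta+\eta\in\Omega^{0,1}(E(\mathfrak h))\oplus\Omega^{1,0}(E(\mathfrak m)),\qquad \bar v=-\beta^*+\eta^* .$$
Given a grading $\zeta$, let $N_\zeta$ be the self-adjoint operator $\mathrm{ad}\,\zeta-p$ on $(p,q)$-forms.

**Lemma 3.3.** *If $D+a$ is flat, then $\|\varphi+\eta\|^2=\|\varphi\|^2-\langle N_\zeta v,v\rangle$.*

*Proof.* Put $\varphi'=\varphi+\eta$. The $\mathfrak h$-part of the flatness equation is
$$F_A+d_A(\beta-\beta^*)-[\beta\wedge\beta^*]+[\varphi'\wedge\varphi'^*]=0 .$$
Apply $i\int B(\zeta,\cdot)$, using $d_A\zeta=0$ and $F_A=-[\varphi\wedge\varphi^*]$. This gives
$$\langle[\zeta,\beta],\beta\rangle+\langle[\zeta,\varphi'],\varphi'\rangle=\|\varphi\|^2 .$$
Since $N_\zeta\varphi=0$, the second term equals $\|\varphi'\|^2+\langle N_\zeta\eta,\eta\rangle$. $\square$

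**Lemma 3.4** (Goldman [Go1]). *Let $a$ be a real harmonic $1$-form with $\int B(u,[a\wedge a])=0$ for all $u\in\mathfrak z$. Then there is a smooth path of flat connections $D+a_t$ with $a_t=ta+O(t^2)$.*

*Proof.* Let $\mathsf G$ be the Green operator and $\star$ the Hodge star. Put $\hat D=\theta D\theta$, so that $D^*=-\star\hat D\star$. For small $t$, solve
$$a_t=ta-\tfrac12D^*\mathsf G[a_t\wedge a_t]$$
by the implicit function theorem. Then $a_t=ta+\star\hat D\gamma_t$ for a section $\gamma_t$.

By Stokes' theorem, $\int B(\star\hat D\gamma\wedge b)=0$ whenever $D^*b=0$. Also, $\mathrm{ad}\,u$ commutes with $\hat D$ for $u\in\mathfrak z$. Therefore
$$\int B(u,[a_t\wedge a_t])=\int B([u,a_t]\wedge a_t)=t^2\int B([u,a]\wedge a)=0 .$$
So $[a_t\wedge a_t]$ has no harmonic part, and $Da_t=-\frac12[a_t\wedge a_t]$. $\square$

*Proof of Proposition 3.1.* Among the minimizers in $\mathcal U$, choose $\rho$ with $\dim\mathfrak z$ least.

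**Step 1: $\mathfrak z$ is abelian.** Let $u\in\mathfrak z$ be $\mathfrak k$-valued, and let $\ell:\pi_1X\to\mathbb Z$ be surjective. Put $\rho_t(\gamma)=\rho(\gamma)\exp(t\ell(\gamma)u)$. The group $\exp(\mathbb Ru)$ fixes the image of the harmonic map pointwise. So the same harmonic map is $\rho_t$-equivariant, and $\rho_t$ is a minimizer for small $t$.

The decomposition $\mathfrak g=\mathfrak z\oplus\mathfrak z^\perp$ is $\rho_t$-invariant, and for small $t$ there are no nonzero invariants in $\mathfrak z^\perp$. Minimality of $\dim\mathfrak z$ forces $[u,\mathfrak z]=0$. Thus the $\mathfrak h$-part $\mathfrak z_{\mathfrak h}$ is central in $\mathfrak z$. Then $B([\mathfrak z_{\mathfrak m},\mathfrak z_{\mathfrak m}],\mathfrak z_{\mathfrak h})=0$. As $B$ is nondegenerate on $\mathfrak z_{\mathfrak h}$, the algebra $\mathfrak z$ is abelian.

**Step 2: there is a grading commuting with $\mathfrak z$.** Let $a$ be the harmonic part of $\psi$. It commutes with $\mathfrak z$, so Lemma 3.4 applies. By (F1), the function $\|\varphi+\eta_t\|^2$ has a local minimum at $t=0$. Its derivative there is $\langle a,\psi\rangle=\|a\|^2$, so $a=0$.

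Since also $D^*\psi=0$, the form $\psi$ lies in the image of $\star\hat D$. Applying $\theta$, we get $\star\psi=D\xi$ for a unique real section $\xi\perp\mathfrak z$. By uniqueness, $\xi$ commutes with $\mathfrak z$. The section $\Delta\xi=\pm\star[\psi\wedge\psi]$ is $\mathfrak k$-valued, and $\Delta$ commutes with $\theta$ on sections by (F2). Hence $\xi$ is $\mathfrak k$-valued. The equation $D\xi=\star\psi$ now says that $d_A\xi=0$ and $[\xi,\varphi]=i\varphi$. So $\zeta_0=-i\xi$ is a grading.

**Step 3: optimizing the grading.** Let $\mathfrak t$ be the space of $i\mathfrak k$-valued elements of $\mathfrak z$. For each $x\in\mathfrak t$, the section $\zeta_0+x$ is a grading commuting with $\mathfrak z$.

Let $\mathcal H$ be the space of harmonic forms in $\Omega^{0,1}(E(\mathfrak h))\oplus\Omega^{1,0}(E(\mathfrak m))$. The self-adjoint operators $(-1)^p\theta$ and $N_\zeta$ commute with $D''$. By (F2), $N_\zeta$ therefore preserves $\mathcal H$, and its $k$-eigenspace there is $\mathbb H^1(C_k)$.

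Choose an orthonormal basis $v_j$ of $\mathcal H$ diagonalizing all the operators $N_{\zeta_0+x}$. Their eigenvalues have the form $k_j+\lambda_j(x)$ with $\lambda_j\in\mathfrak t^*$. If for some $x$ all the eigenvalues are $\le0$, then Lemma 3.2 finishes the proof.

Suppose not. Then the convex piecewise linear function $\max_j(k_j+\lambda_j(x))$ is positive, so it attains a minimum $\kappa>0$ at some $x$. Put $\zeta=\zeta_0+x$. At a minimum, $0$ lies in the convex hull of those $\lambda_j$ whose eigenvalue is $\kappa$. Write $\sum t_j\lambda_j=0$ for such a convex combination, and put $v=\sum\sqrt{t_j}\,v_j$. Then
$$\|v\|=1,\qquad N_\zeta v=\kappa v,\qquad \langle[u,v],v\rangle=0\quad(u\in\mathfrak z_{\mathfrak h}).$$

We check that $a=v+\bar v$ satisfies the hypothesis of Lemma 3.4. For $u\in\mathfrak z_{\mathfrak h}$,
$$i\int B(u,[a\wedge a])=2\langle[u,v],v\rangle=0 .$$
The $\mathfrak m$-part of $[a\wedge a]$ is $2[\beta\wedge\eta]$ plus its conjugate. These have $\mathrm{ad}\,\zeta$-weights $\pm(2\kappa+1)\ne0$. They pair trivially with $\mathfrak z_{\mathfrak m}$, which has weight $0$.

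Lemmas 3.4 and 3.3 now give nearby representations of energy at most $\|\varphi\|^2-\kappa t^2+O(t^3)$. This contradicts minimality. $\square$

## 4. The Lie-theoretic dichotomy

In this section $H=\mathrm{Int}(\mathfrak g)^\theta$. Fix $\zeta\in i\mathfrak k$, let $H_0$ be its centralizer in $H$, and put
$$\Omega=\{e\in\mathfrak m_1:\ \mathrm{ad}\,e:\mathfrak h_k\to\mathfrak m_{k+1}\text{ is bijective for all }k>0\}.$$
Assume that $\mathfrak m_1\ne0$ and $\Omega\ne\emptyset$. The set $\Omega$ is the nonvanishing locus of a product of determinants, so it is an irreducible affine variety.

Apply Vinberg's theory [Vi] to the $\mathbb Z$-graded reductive algebra $\bigoplus_{k\text{ even}}\mathfrak h_k\oplus\bigoplus_{k\text{ odd}}\mathfrak m_k$. It shows that $H_0$ has finitely many orbits on $\mathfrak m_1$, and that each nonzero $e\in\mathfrak m_1$ lies in a triple with $h\in\mathfrak h_0$ and $f\in\mathfrak m_{-1}$. In particular, $\Omega$ has only constant invariant functions, and it contains a unique closed orbit.

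**Theorem 4.1.** *Either $G$ is Hermitian and $\mathfrak m_1$ is contained in $\mathfrak m^+$ or $\mathfrak m^-$, or each $e$ in the closed orbit of $\Omega$ is nonzero and its triple is magical.*

*Proof.* If $0\in\Omega$, then $\mathfrak h=\mathfrak h_0$. So $\zeta$ is central in $\mathfrak h$, and the first alternative holds. Assume from now on that $0\notin\Omega$.

**Step 1: strings.** Take any $e\in\Omega$ and its triple. The element $s=\zeta-h/2\in\mathfrak h$ commutes with the triple. Decompose $\mathfrak g$ into *strings*: $\theta$-stable irreducible $\mathfrak{sl}_2$-modules $V_n$, of dimension $n+1$, on which $s$ acts by a real scalar $\sigma$. The weight vectors of a string lie alternately in $\mathfrak h$ and $\mathfrak m$. Their $\zeta$-weights run from $\sigma-n/2$ at the bottom to $\sigma+n/2$ at the top.

By the definition of $\Omega$, a top in $\mathfrak h$ has $\sigma+n/2\le0$, and a bottom in $\mathfrak m$ has $\sigma-n/2\le1$. The dual of each string also occurs in $\mathfrak g$. It has the opposite $\sigma$, and the $\theta$-types of its top and bottom are interchanged. Applying the two inequalities to a string and its dual gives:

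- **(a)** If $n$ is even and the top is in $\mathfrak h$, then $n=\sigma=0$.
- **(b)** If $n$ is even and the top is in $\mathfrak m$, then $|\sigma|\le1+n/2$.
- **(c)** If $n$ is odd, then $\sigma\ge n/2$ when the top is in $\mathfrak m$, and $\sigma\le-n/2$ when it is in $\mathfrak h$.

We also use a sign rule. If two strings $V_n,V_{n'}$ have tops with $\theta$-eigenvalues $\epsilon,\epsilon'$, then the top of $V_{n+n'-2i}\subset V_n\otimes V_{n'}$ has eigenvalue $(-1)^i\epsilon\epsilon'$.

Now take $e$ in the closed orbit. Its stabilizer in $H_0$ is reductive, by Matsushima's theorem. The part of $\mathfrak h_0\cap\ker\mathrm{ad}\,e$ of positive $h$-weight is an ideal of nilpotent elements, so it vanishes. Hence *the inequalities in (c) are strict*.

**Step 2: if all strings are even, the triple is magical.** By (a), every nontrivial string has its top in $\mathfrak m$. Let $x\in\mathfrak m$ centralize the triple. Its bracket with such a top is a highest weight vector in $\mathfrak h$ of positive even weight, so it is zero. Thus $x$ commutes with all nontrivial strings. These generate a nonzero ideal of $\mathfrak g$, hence all of $\mathfrak g$. So $x=0$, and the triple is magical.

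**Step 3: odd strings give a three-step grading.** Suppose there are odd strings. Let $U$ be the sum of those with top in $\mathfrak m$, let $U^-$ be the sum of those with top in $\mathfrak h$, and let $\mathfrak l$ be the sum of the even strings.

We claim that $[U,U]=0$. In the tensor product of two strings of $U$, consider the summand $V_{n''}$ with $n''=n+n'-2i$. Its top has sign $(-1)^i$, and by strictness its $s$-eigenvalue exceeds $n''/2+i$. A nonzero image of this summand in $\mathfrak g$ would contradict (a) if $i$ is even, and (b) if $i$ is odd. This proves the claim. Likewise $[U^-,U^-]=0$.

Both $U$ and $U^-$ are $B$-isotropic, and $B([\mathfrak l,U],U)=B(\mathfrak l,[U,U])=0$. Hence $[\mathfrak l,U]\subset U$, and similarly for $U^-$. So $\mathfrak g=U^-\oplus\mathfrak l\oplus U$ is a grading. It is the decomposition into the $-1,0,1$ eigenspaces of some $y\in\mathfrak h$.

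The $\zeta$-weights are positive on $U$ and exceed $1$ on $U\cap\mathfrak m$. Dually for $U^-$. It follows that $\mathfrak h_0$ and $\mathfrak m_{\pm1}$ lie in $\mathfrak l$.

Keep $U$ and $y$ fixed, and **let $e$ now be an arbitrary element of $\Omega$**. Its triple $(e,h,f)$ lies in $\mathfrak l$. The map $\mathrm{ad}\,e:U\cap\mathfrak h\to U\cap\mathfrak m$ is injective, and the two spaces have equal dimension, so it is bijective. Thus, for the new triple too, every string in $U$ has its top in $\mathfrak m$ and its bottom in $\mathfrak h$.

**Step 4: the weights of $h$ on $U$ are $\pm1$.** Let $n$ be the largest weight of $h$ on $U$. It is odd. Suppose that $n>1$.

Choose a compact real form of $\mathfrak g$ whose adjoint operation $\dagger$ satisfies $e^\dagger=f$, $h^\dagger=h$ and $y^\dagger=y$. Choose a $\dagger$-stable Cartan subalgebra containing $y$ and $h$, and order the roots lexicographically, starting with $y$ and then $h$. A root vector $u$ for the highest root then lies in $U$ and has $h$-weight $n$. Scale $u$ so that $x=[u,u^\dagger]$ is the coroot, and scale the invariant Hermitian form so that $\|u\|=1$.

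The highest root is long and $[u,U]=0$. So $\mathrm{ad}\,x$ has eigenvalue $2$ on $u$, and only the eigenvalues $0$ and $1$ on $U\cap u^\perp$. Let $W\cong V_n$ be the module generated by $u$, with orthonormal weight basis $u_0=u,u_1,\dots,u_n$. Put $d_k=\langle[x,u_k],u_k\rangle$. Then
$$d_0=2,\qquad 0\le d_k\le1\quad(k\ge1).$$

The weight $n$ space of $U$ lies in $\mathfrak m$, and hence so does its dual, the weight $-n$ space of $U^-$. So $W$ has its top in $\mathfrak m$, and $W^\dagger$ has its top in $\mathfrak h$. By the sign rule, the top of $V_{2j}\subset W\otimes W^\dagger$ has sign $(-1)^j$. By (a), $x$ therefore has components only in modules $V_{2j}$ with $j=0$ or $j$ odd.

The Weyl element $w\in\mathrm{SU}(2)$ acts on the zero weight space of $V_{2j}$ by $(-1)^j$. So $x+wx$ commutes with the triple. By Schur's lemma, $d_k+d_{n-k}$ is independent of $k$. Comparing $k=0$ with $0<k<n$ gives
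$$(d_0,\dots,d_n)=(2,1,\dots,1,0).$$

Define an $\mathrm{SU}(2)$-equivariant operator $R$ on $W\otimes W$ by
$$\langle R(a\otimes b),c\otimes d\rangle=\langle[[a,c^\dagger],b],d\rangle .$$
Since $[U,U]=0$, the right side is symmetric in $a,b$. So $R$ kills $\Lambda^2W$. Let $S$ be the flip of $W\otimes W$, and put $R'=R-1-S$. Then $R'$ also kills $\Lambda^2W$, and it acts on $V_{2n-2i}$ by a scalar $r_i$. Moreover,
$$\langle R'(u_0\otimes u_k),u_0\otimes u_k\rangle=d_k-1-\delta_{k0}=\begin{cases}0,&k<n,\\-1,&k=n.\end{cases}$$
The vector $u_0\otimes u_k$ has components only in the $V_{2n-2i}$ with $i\le k$, and its component for $i=k$ is nonzero. By induction, $r_0=\dots=r_{n-1}=0$ and $r_n\ne0$. But $n$ is odd, so $V_0\subset\Lambda^2W$ and $r_n=0$. This contradiction shows that $n=1$.

**Step 5: conclusion.** Put $z=(h+y)/2$. It acts by $1$ on $U\cap\mathfrak m$, by $-1$ on $U^-\cap\mathfrak m$, and by $0$ on $(U\oplus U^-)\cap\mathfrak h$. Since $\mathfrak g$ is simple, $\mathfrak l=[U,U^-]$. So $\mathrm{ad}\,z$ has eigenvalues $0,\pm1$, and $\theta=\exp(\pi i\,\mathrm{ad}\,z)$. Thus $G$ is Hermitian, and $[z,e]=e$ shows that $e\in\mathfrak m^+\cup\mathfrak m^-$. This holds for every $e$ in the dense subset $\Omega$ of $\mathfrak m_1$, which gives the first alternative. $\square$

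A Higgs field with values in $\Omega$ need not stay in one orbit, so one more step is needed.

**Proposition 4.2.** *In the magical case, every $H_0$-bundle with a Higgs field taking all its values in $\Omega$ has Slodowy form.*

*Proof.* Let $e$ lie in the closed orbit, with stabilizer $C_0\subset H_0$. For $c\in C_0$, we have
$$ch-h\in\mathfrak h\cap\ker\mathrm{ad}\,e\cap[e,\mathfrak g],$$
and this space is zero for a magical triple. So $C_0$ centralizes the triple.

Put $\mathfrak n=\mathfrak m_1\cap\ker\mathrm{ad}f$, so that $\mathfrak m_1=[\mathfrak h_0,e]\oplus\mathfrak n$. The element $s\in\mathrm{Lie}\,C_0$ acts on $\mathfrak n$ with eigenvalues of the form $1+n/2>0$. Thus $\exp(ts)$ contracts $e+\mathfrak n$ to $e$ as $t\to-\infty$. In particular, $e+\mathfrak n\subset\Omega$.

Consider the equivariant map of affine varieties
$$H_0\times_{C_0}(e+\mathfrak n)\longrightarrow\Omega .$$
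Both sides have only constant invariant functions. The map is étale at $[1,e]$ and identifies the closed orbits. By Luna's fundamental lemma [Lu], it is an isomorphism.

Let $\mathbb C^*$ act on $\Omega$ by scaling. The stabilizer of $e$ in $H_0\times\mathbb C^*$ is $\{(c\,t^{-h/2},t)\}\cong C_0\times\mathbb C^*$, and it preserves $\mathfrak n$. Hence
$$\Omega\cong(H_0\times\mathbb C^*)\times_{C_0\times\mathbb C^*}(e+\mathfrak n).$$
The Higgs field is an equivariant map to $\Omega$ from the fibre product of the $H_0$-bundle with the frame bundle of $\omega$. The preimage of $e+\mathfrak n$ is the required reduction. $\square$

### Proof of Theorem C

For a smooth $K$-bundle $E$, define a subbundle $V\subset E(\mathfrak m)$ as follows. Suppose that $G$ is Hermitian, that $E$ reduces to the stabilizer of $z$, and that the mutually dual bundles $E(\mathfrak m^\pm)$ have nonzero degree. Then let $V$ be the one of negative degree, and choose the sign of $z$ so that $V=E(\mathfrak m^+)$. In all other cases put $V=0$.

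Whenever the splitting $E(\mathfrak m^\pm)$ exists, pairing $F_A=-[\varphi\wedge\varphi^*]$ with $z$ gives
$$\|\varphi^+\|^2-\|\varphi^-\|^2=-4\pi\deg E(\mathfrak m^+).\tag{1}$$

Let $\mathcal U$ be an open set disjoint from the Cayley components, on which $\mathcal E$ attains its minimum. Take the minimizer given by Proposition 3.1. Its Higgs field takes values in $\Omega$. If $\varphi\ne0$, then Proposition 4.2 and (F3) exclude the magical case of Theorem 4.1. So $\mathfrak m_1\subset\mathfrak m^\pm$, and $H_0$ preserves $\mathfrak m^\pm$. By (1), we conclude:
$$\textit{some minimizer in }\mathcal U\textit{ has abelian centralizer and }\varphi\in H^0(V\otimes\omega).\tag{2}$$

If $\mathcal U$ is connected, all its minimizers have the same energy and the same topological type. This energy is $0$ if $V=0$, and $-4\pi\deg V$ otherwise. By (1), every minimizer therefore has $\varphi\in H^0(V\otimes\omega)$. This is Theorem C. $\square$

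## 5. Proof of Theorem A

Fix a topological type $E$, and let $V$ be as above. A *pair* is a Higgs bundle $(A,\varphi)$ on $E$ with $\varphi$ valued in $V$. Its deformation complex is
$$C:\quad E(\mathfrak h)\xrightarrow{\ \mathrm{ad}\,\varphi\ }V\otimes\omega .$$
Let $\mathcal S$ be the space of pairs with $\mathbb H^2(C)=0$, in the $C^\infty$ topology. We impose no stability condition.

By Kuranishi theory, each $p\in\mathcal S$ is the centre of a holomorphic family in $\mathcal S$, parametrized by a small ball in $\mathbb H^1(C)$. Its Kodaira–Spencer map is the identity, and every pair near $p$ is complex gauge equivalent to a member of the family.

For a component $\mathcal C$ of $\mathcal X(G)$, let $\mathcal S_{\mathcal C}$ be the closure in $\mathcal S$ of the set of semistable pairs that map to $\mathcal C$.

**Lemma 5.1.** *The sets $\mathcal S_{\mathcal C}$ are open, closed and pairwise disjoint. If $\mathcal C$ is a non-Cayley component of type $E$, then $\mathcal S_{\mathcal C}\ne\emptyset$.*

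*Proof.* By (F1), the semistable locus in a Kuranishi ball is either empty, or connected and dense. In the second case it maps to a single component. This proves the first claim.

For the second, $\mathcal E$ is proper, so (2) applies to $\mathcal U=\mathcal C$. Take the resulting pair. If $V=0$, then $\mathbb H^2(C)=0$. Otherwise, by Serre duality and (F2), $\mathbb H^2(C)^*$ is the space of $\mathfrak m^-$-valued elements $u\in\mathfrak z$. Such a $u$ is nilpotent, and it commutes with $u^*$ because $\mathfrak z$ is abelian. Hence $u=0$. $\square$

Define the set $\mathcal S^\circ$ of *generic* pairs as follows.

- If $V=0$, every pair is generic.
- If $V\ne0$ and $G$ is of non-tube type, a pair is generic if $\varphi$ takes all its values in $O$.
- If $V\ne0$ and $G$ is of tube type, a pair is generic if the section $P(\varphi)$ of $L=E(\chi)\otimes\omega^r$ is nonzero and has only simple zeros.

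For a generic pair the cokernel of $C$ is torsion, so $\mathcal S^\circ\subset\mathcal S$.

**Lemma 5.2.** *If $\mathcal S_{\mathcal C}\ne\emptyset$, then some semistable generic pair maps to $\mathcal C$.*

*Proof.* We may assume $V\ne0$. Among the semistable pairs in $\mathcal S$ that map to $\mathcal C$, choose one for which the generic rank of $\varphi$ is largest. Let $\mathcal Q$ be the cokernel of $C$. The map $\mathbb H^1(C)\to H^0(\mathcal Q)$ is surjective.

Suppose the generic rank is less than $r$. By Lemma 3.2, applied with $\zeta=z$ and $k=0$, some section of $\mathcal Q$ is nonzero at a general point $x$. Along a corresponding curve in the Kuranishi ball, $\varphi_t(x)$ is not tangent to the orbit of $\varphi(x)$. Its rank therefore increases, which is a contradiction.

So $\mathcal Q$ is torsion, and $H^0(\mathcal Q)$ surjects onto every fibre of $\mathcal Q$. After shrinking the ball, the evaluation map $(b,x)\mapsto\varphi_b(x)$ is therefore transverse to every rank stratum in $V\otimes\omega$. By Sard's theorem, so is $\varphi_b$ for almost every $b$. Such a $\varphi_b$ misses the strata of complex codimension at least $2$, and meets $O'$ transversally in tube type. It is therefore generic. $\square$

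Suppose $V\neq0$ and $G$ is of tube type, and put $d=\deg L$. If a non-Cayley component of type $E$ exists, then Lemmas 5.1 and 5.2 give $d\ge0$. If $d=0$, the generic pair takes all its values in the magical orbit $O$. It then has Slodowy form with $\nu=0$, contrary to (F3). So we may assume $d>0$.

By Lemmas 5.1 and 5.2, Theorem A now follows from the next proposition.

**Proposition 5.3.** *The space $\mathcal S^\circ$ is path connected, provided that $d>0$ in the tube case.*

If $V=0$, then $\mathcal S^\circ$ is the affine space of connections.

In non-tube type, $\mathfrak m^+\setminus O$ has real codimension at least $4$, while $X\times[0,1]$ has dimension $3$. So any two smooth $O$-valued sections are joined by a smooth path $\varphi_t$ of such sections. The bundle map $\mathrm{ad}\,\varphi_t:E(\mathfrak h)\to V\otimes\omega$ is surjective. We can therefore solve $\bar\partial_{A_t}\varphi_t=0$ for $A_t$, smoothly in $t$. For each $t$ the solutions form an affine space, so the endpoints can be prescribed.

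The tube case needs a topological lemma.

**Lemma 5.4.** *Let $\delta$ be a smooth section of $L$ with at least one zero, all of its zeros being nondegenerate. Then the space $\Gamma_\delta$ of smooth sections $\varphi$ of $V\otimes\omega$ with $P(\varphi)=\delta$ is nonempty and path connected.*

*Proof.* If $r=1$, then $P$ is an isomorphism. Assume $r\ge2$, and let $F=P^{-1}(1)$.

By Kato–Matsumoto [KM], the Milnor fibre of a function whose critical locus has complex codimension $m$ is $(m-2)$-connected. So $F$ is simply connected, by (F4). Let $T$ be the monodromy of $P:O\to\mathbb C^*$. The Hurewicz theorem and the Wang sequence identify the coinvariants of $T$:
$$\pi_2(F)_T\cong H_2(O).\tag{3}$$
The complement of $O\cup O'$ has real codimension at least $6$, so $H_2(O\cup O')=0$. By the Gysin sequence,
$$\text{the tube map }H_1(O')\to H_2(O)\text{ is surjective.}\tag{4}$$

Near each zero, trivialize the bundles and use $\delta$ as a smooth coordinate $w$. Elements of $\Gamma_\delta$ become local sections $\sigma(w)$ of $P:\mathfrak m^+\to\mathbb C$, with $\sigma(0)\in O'$. Since $P$ is a submersion along $O'$, a neighbourhood of $O'$ is diffeomorphic over $\mathbb C$ to a neighbourhood of $O'\times0$ in $O'\times\mathbb C$. Consequently:

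$(\ast)$ Any path in $O'$ from $\sigma(0)$ to $\sigma'(0)$ extends to a path of local sections from $\sigma$ to $\sigma'$, defined on a common disc.

Let $X_0$ be the complement of small open discs about the zeros. Over $X_0$, elements of $\Gamma_\delta$ are sections of a fibre bundle with simply connected fibre $F$. Sections over the discs therefore extend, and $\Gamma_\delta\ne\emptyset$.

Let $\varphi_0,\varphi_1\in\Gamma_\delta$. Since $O'$ is connected, $(\ast)$ and homotopy extension allow us to assume that they agree on the discs. The only obstruction to a homotopy relative to the discs is then the difference class in
$$H^2(X_0,\partial X_0;\pi_2F)\cong H_0(X_0;\pi_2F),$$
with local coefficients. The corresponding group for an annulus $\Lambda=\{\varepsilon\le|w|\le2\varepsilon\}$ about one zero surjects onto this group. The group for $\Lambda$ is (3). Under (3), the difference class of two sections over $\Lambda$ that agree on $\partial\Lambda$ is the homology class of the torus they form.

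It remains to realize every class in $H_2(O)$ by deforming $\varphi_0$ within $\Gamma_\delta$. Take a loop in $O'$, and extend it by $(\ast)$ to a loop $\sigma_t$ of local sections based at $\varphi_0$. Let $\lambda$ be a cutoff function equal to $1$ on $[0,\varepsilon]$ and to $0$ near $2\varepsilon$. Then
$$w\longmapsto\sigma_{t\lambda(|w|)}(w),\qquad0\le t\le1,$$
defines a path in $\Gamma_\delta$ starting at $\varphi_0$. Its endpoint agrees with $\varphi_0$ outside $\Lambda$. Up to sign, their difference class is the tube over the loop. By (4), every class arises in this way. Finitely many loops generate $H_1(O')$, so one sufficiently small $\varepsilon$ works for all classes. $\square$

*Proof of Proposition 5.3 in tube type.* Let $\mathcal D$ be the space of pairs $(\bar\partial_L,\delta)$, where $\bar\partial_L$ is a holomorphic structure on $L$ and $\delta$ is a nonzero holomorphic section with simple zeros.

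The space $\mathcal D$ is path connected. Indeed, its quotient by $C^\infty(X,\mathbb C^*)$ is the configuration space of $d$ distinct unordered points of $X$. Its quotient by the identity component of that group is the pullback of the universal cover of $\mathrm{Pic}^d(X)$ under the Abel–Jacobi map. This pullback is connected because $d>0$: moving one point around loops generates $\pi_1\mathrm{Pic}^d(X)=H_1(X,\mathbb Z)$.

Consider the map $\mathcal S^\circ\to\mathcal D$ given by $\delta=P(\varphi)$. For every $x\in O\cup O'$, the map
$$\ker d\chi\longrightarrow\ker dP_x,\qquad \xi\longmapsto[\xi,x]\tag{5}$$
is surjective. On $O$, this follows from $[\mathfrak h,x]=\mathfrak m^+$ and $dP_x([\xi,x])=d\chi(\xi)P(x)$. On $O'$, we have $[\mathfrak h,x]=\ker dP_x$, and $d\chi$ is nonzero on the stabilizer of $x$. To see the latter, take $x=e_1+\dots+e_{r-1}$ and the coroot belonging to $e_r$.

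Given $(\bar\partial_L,\delta)\in\mathcal D$ and $\varphi\in\Gamma_\delta$, choose a connection $A_0$ inducing $\bar\partial_L$. Then $\bar\partial_{A_0}\varphi$ takes values in $\ker dP_\varphi$. By (5), we can correct $\bar\partial_{A_0}$ by a $\ker d\chi$-valued form so that $\varphi$ becomes holomorphic. The corrections form an affine space, and they can be chosen smoothly in parameters. Together with Lemma 5.4, this shows that $\mathcal S^\circ\to\mathcal D$ is surjective with path connected fibres.

Smooth paths in $\mathcal D$ also lift for a short time in both directions from any point of $\mathcal S^\circ$. One lifts $\delta_t$ to $\varphi_t$, using that $P$ is a submersion along the compact image of $\varphi$, and then solves for $A_t$ as above. Cover a path in $\mathcal D$ by finitely many such lifts, and join them within fibres. This proves Proposition 5.3, and hence Theorem A. $\square$

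## 6. Proofs of Theorem B and Corollary D

Let $G$ be connected and Hermitian, with universal cover $\tilde G$. The preimage of $K$ is $\tilde K=\mathbb R\times K_s$, where $K_s$ is compact and simply connected. Put
$$e=e_1+\dots+e_r,\qquad h=[e,e^*],\qquad J=2\pi iz,\qquad Y=J-\pi ih .$$
The triple $(e,h,e^*)$ gives a homomorphism $\iota:\widetilde{\mathrm{SL}}_2\mathbb R\to\tilde G$. Let $r_t\in\widetilde{\mathrm{SL}}_2\mathbb R$ be the rotation with $\iota(r_t)=\exp(\pi ith)$. It acts on the universal cover of $\mathbb{RP}^1=\mathbb R/\mathbb Z$ as translation by $t$.

Let $M$ be the identity component of the stabilizer of $e$ in $\tilde K$. It commutes with the image of $\iota$. The element $Y$ is central in $\mathrm{Lie}\,M$, and it vanishes exactly in tube type.

Let $\tau:\tilde K\to\mathbb R$ be the homomorphism with kernel $K_s$ and $\tau(\iota(r_t))=t$. For an obstruction class $c\in\pi_1G\subset Z(\tilde G)$, the Milnor–Wood inequality reads $|\tau(c)|\le2g-2$. Equality defines maximality.

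**Lemma 6.1.** *Let $c\in Z(\tilde G)$ and $t=\tau(c)$. There are $q\in\tilde K$ and $k_1,k_2\in M$ such that*
$$qk_1q^{-1}=c^{-1}\iota(r_t)k_2$$
*and $k_2k_1^{-1}$ is a commutator in $M$.*

*Proof.* **Tube type.** Here $c'=c^{-1}\iota(r_t)$ is central in $K_s$. The Weyl element of the triple induces an involution of $\mathrm{Lie}\,K_s$ with fixed algebra $\mathrm{Lie}\,M$. Like every automorphism of finite order, this involution preserves some maximal torus and Weyl chamber.

It therefore fixes the point $x_0$ of the fundamental alcove at which, in each simple factor, all simple affine roots take the same value. So $k=\exp x_0$ lies in $M$. The centre of $K_s$ acts on the alcove by automorphisms of the extended Dynkin diagram, so it also fixes $x_0$. Hence $c'k$ is conjugate to $k$. Take $k_1=k_2=k$.

**Non-tube type.** By (F4), $O$ is $2$-connected. By the polar decomposition, it deformation retracts onto $\tilde K\cdot e$. So the stabilizer of $e$ in $\tilde K$ is connected and simply connected. It therefore equals $M$, and $c\in M$.

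Since $B(Y,J)=B(Y,Y)\ne0$, we have $M=\exp(\mathbb RY)\times(M\cap K_s)$. Thus $M\cap K_s$ is compact, connected and simply connected, hence semisimple. By Gotô's theorem, each of its elements is a commutator.

There are two systems of $r$ strongly orthogonal roots of $\mathfrak m^+$ whose union is linearly independent:

- for $\mathfrak{su}(r,r')$ with $r<r'$, take $\{\epsilon_j-\epsilon'_j\}$ and $\{\epsilon_j-\epsilon'_{j+1}\}$;
- for $\mathfrak{so}^*(4r+2)$, take $\{\epsilon_{2j-1}+\epsilon_{2j}\}$ and $\{\epsilon_{2j}+\epsilon_{2j+1}\}$;
- for $\mathfrak e_{6(-14)}$, take the half-spin weights $\{(+{+}{+}{+}{+}),(+{-}{-}{-}{-})\}$ and $\{(+{+}{-}{-}{+}),(-{+}{+}{+}{-})\}$.

Let $e$ and $e'$ be the corresponding sums of normalized root vectors. They are $K$-conjugate, say $\mathrm{Ad}(q)e'=e$. By linear independence, some $\xi$ in the compact Cartan subalgebra satisfies $[\xi,e]=0$ and $[\xi,e']=2\pi ie'$. Then $\xi$ and $\xi'=\mathrm{Ad}(q)\xi-J$ both lie in $\mathrm{Lie}\,M$. The required identity holds with
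$$k_1=\exp(t\xi),\qquad k_2=c\exp(tY)\exp(t\xi').$$
Applying $\tau$ to the identity gives $k_2k_1^{-1}\in M\cap K_s$, so this element is a commutator. $\square$

**Proposition 6.2.** *If $c\in\pi_1G$ and $|\tau(c)|<2g-2$, then some representation with obstruction class $c$ sends a standard generator of $\pi_1X$ into $K$.*

*Proof.* We use the following result of Eisenbud–Hirsch–Neumann [EHN, Theorems 2.3 and 4.1]. An element of $\widetilde{\mathrm{SL}}_2\mathbb R$ that moves some point of $\mathbb R$ by less than $2m-1$ is a product of $m$ commutators.

Put $t=\tau(c)$. We first choose $\alpha\in\mathbb R$ and $p\in\widetilde{\mathrm{SL}}_2\mathbb R$ such that
$$\gamma=r_\alpha\,p\,r_{-\alpha-t}\,p^{-1}$$
is a product of $g-1$ commutators. If $|t|<2g-3$, take $\alpha=0$ and $p=1$.

If $2g-3\le t<2g-2$, take $\alpha=(2g-2-t)/2>0$. Then $-\alpha-t$ lies in the interval $(2-2g,3-2g)$. The displacement of a given point by a conjugate of $r_{-\alpha-t}$ can be any number in that interval. Choosing it close to $3-2g$ makes $\gamma$ move the point by less than $2g-3$. Negative $t$ is treated symmetrically.

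With $q,k_1,k_2$ as in Lemma 6.1, put
$$a_1=\exp(\alpha J)k_1\in\tilde K,\qquad b_1=\iota(p)q .$$
Then
$$a_1=\iota(r_\alpha)\exp(\alpha Y)k_1,\qquad b_1a_1b_1^{-1}=c^{-1}\iota(p\,r_{\alpha+t}\,p^{-1})\exp(\alpha Y)k_2 .$$
Hence $[a_1,b_1]=c\,\iota(\gamma)\,k_1k_2^{-1}$. Since $M$ commutes with the image of $\iota$, the element $\iota(\gamma)^{-1}k_2k_1^{-1}$ is a product $\prod_{j=2}^g[a_j,b_j]$. Therefore $\prod_{j=1}^g[a_j,b_j]=c$, and projecting to $G$ gives the representation. $\square$

*Proof of Theorem B.* Cayley components and maximal components consist of discrete and faithful representations, by (F3), (F4) and [GLW]. Let $\mathcal C$ be any other component. It suffices to find a representation in $\mathcal C$ that sends a nontrivial element into a compact subgroup. This property passes to semisimplifications.

If $V=0$, then by (2) the component contains a representation into $K$.

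If $V\ne0$ and $\rho\in\mathcal C$, then $\mathrm{Ad}\circ\rho$ preserves the complex structure of the symmetric space. It thus takes values in the connected adjoint group, because the centralizer of $z$ in $\mathrm{Int}(\mathfrak g)$ is connected. It is not maximal. By Theorem A for that group, it can be joined by a path to a representation given by Proposition 6.2. Lift this path through the finite covering $G\to\mathrm{Ad}\,G$, starting at $\rho$. The lifted endpoint sends a generator into a compact subgroup. This proves the first assertion.

The component of a $\Theta$-positive representation consists of discrete and faithful representations [GLW, BGLPW]. Non-tube Hermitian groups have no positive structure, so this component is a Cayley component. The converse is (F3). $\square$

*Proof of Corollary D.* By Theorem A, we need only determine which classes $c$ occur outside the Cayley components.

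If $G$ is not Hermitian, the universal cover of $K$ is compact and semisimple. Every $c$ is a commutator there, so it is realized by a representation into $K$. Such a representation is not in a Cayley component.

If $G$ is Hermitian, Proposition 6.2 realizes every $c$ with $|\tau(c)|<2g-2$. In tube type, the maximal components are the Cayley components.

Finally, suppose that $G$ is of non-tube type and $t=\tau(c)=\pm(2g-2)$. A Fuchsian representation writes $r_t$ as a product of $g$ commutators. The element $c\,\iota(r_t)^{-1}$ fixes $e$, so it lies in $M\cap K_s$ and is a commutator there. Hence $c$ is realized in this case too. $\square$
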